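\documentclass[10pt,letterpaper]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{examples}[theorem]{Examples}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\def\R{\mathbb{R}}
\def\rn{\mathbb{R}^N}
\def\sn{\mathbb{S}^N}
\def\eps{\varepsilon}
\def\vt{\vartheta}
\def\cB{\mathcal{B}}
\def\cD{\mathcal{D}}
\def\cH{\mathcal{H}}
\def\cK{\mathcal{K}}
\def\cV{\mathcal{V}}
\def\cX{\mathcal{X}}
\def\be{\mathbf{e}}
\def\one{\mathbf{1}}
\def\nn{\mathsf{n}}
\def\fm{\mathfrak{m}}
\def\fe{\mathfrak{e}}
\def\fq{\mathfrak{q}}
\def\ii{\mathrm{i}}
\DeclareMathOperator{\dv}{div}

\title{Conformal starshapedness is the only obstruction\\ for critical equations with a sharp change of sign}
\author{Claude}
\date{Autonomous unpublished manuscript}

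\begin{document}
\maketitle

\begin{abstract}
We consider the equation $-\Delta u=Q_\Omega|u|^{2^*-2}u$ in $\rn$, $N\geq3$, where $Q_\Omega$ equals $1$ in a smooth bounded open set $\Omega$ and $-1$ outside it. We prove that it has infinitely many sign-changing solutions unless $\Omega$ is starshaped with respect to a conformal vector field. No thin hole, symmetry or nontrivial topology is required. If $\partial\Omega$ is real analytic, this condition is also necessary for the existence of one nontrivial solution.
\smallskip

\emph{Key words and phrases:} Critical exponent, indefinite nonlinearity, nodal solutions, Poho\v{z}aev identity.
\smallskip

\emph{2020 Mathematics Subject Classification:} 35J61, 35B33, 35B08, 35J20.
\end{abstract}

\section{Introduction}

Throughout the paper $N\geq 3$, and $\Omega\subset\rn$ is a nonempty bounded open set with smooth boundary, which may have several components. Set $Q_\Omega:=\one_\Omega-\one_{\rn\smallsetminus\Omega}$ and $2^*:=\frac{2N}{N-2}$. We study the problem
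\begin{equation}\label{eq:problem}
\begin{cases}
-\Delta u=Q_\Omega(x)|u|^{2^*-2}u,\\
u\in D^{1,2}(\rn).
\end{cases}
\end{equation}
Equations of this form are limit problems for models of waveguides with a shrinking self-focusing core; see \cite{as,chs}.

Clapp, Faya and Salda\~na \cite{cfs} showed that the solvability of \eqref{eq:problem} depends on the shape of $\Omega$. There is no nontrivial solution if $\Omega$ is strictly starshaped. In the opposite direction, \cite[Theorem 1.3]{cfs} treats sets that contain a tubular neighborhood of a closed submanifold $M$, except for a sufficiently thin hole around $M$. It gives as many positive solutions as the cup-length of $M$. The behavior of a solution as a hole shrinks to a point is described in \cite{cps}. Infinitely many solutions are obtained in \cite[Theorem 1.5]{cfs} when $\Omega$ is invariant under a group of linear isometries all of whose orbits in $\overline\Omega$ are infinite.

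For the critical Dirichlet problem, the small hole of Coron \cite{c} was replaced by a homological assumption by Bahri and Coron \cite{bc}. Some contractible domains carry solutions too \cite{p}. So one should not expect topology to decide solvability, and the natural question is whether identities of Poho\v{z}aev type are the only obstruction. We show that, for \eqref{eq:problem}, they are.

The conformal vector fields of $\rn$ are
$$X(x)=a+Ax+cx+2(b\cdot x)x-|x|^2b,\qquad a,b\in\rn,\quad c\in\R,\quad A^T=-A.$$
Let $\nu$ be the outer unit normal of $\Omega$. We call $\Omega$ \emph{conformally starshaped} if one of these fields satisfies $X\cdot\nu\geq0$ and $X\cdot\nu\not\equiv0$ on $\partial\Omega$. We add the word \emph{strictly} if $X\cdot\nu>0$ on a dense subset of $\partial\Omega$. Conditions of this kind are familiar from nonexistence theory \cite{kw,r}.

\begin{theorem}\label{thm:main}
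Let $N\geq3$.
\begin{itemize}
\item[$(i)$] If $\Omega$ is not conformally starshaped, then \eqref{eq:problem} has a sequence of sign-changing solutions whose energies tend to infinity.
\item[$(ii)$] If $\Omega$ is strictly conformally starshaped, then $u=0$ is the only solution of \eqref{eq:problem}.
\end{itemize}
\end{theorem}

Statement $(ii)$ is a routine extension of \cite[Theorem 1.2]{cfs}. The content of the theorem is $(i)$. It has the following consequences.

\begin{corollary}\label{cor:analytic}
If $\partial\Omega$ is real analytic, the following are equivalent: \eqref{eq:problem} has a nontrivial solution; it has infinitely many sign-changing solutions; $\Omega$ is not conformally starshaped.
\end{corollary}

\begin{corollary}\label{cor:topology}
If $\Omega$ is not contractible, then \eqref{eq:problem} has sign-changing solutions of arbitrarily large energy.
\end{corollary}

\begin{examples}
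Problem \eqref{eq:problem} has infinitely many solutions in each of the following cases.
\begin{enumerate}
\item[$(a)$] $\Omega$ misses a closed submanifold $M$ and contains the boundary of a tubular neighborhood of $M$. Indeed, a normal sphere lies in $\Omega$ and links $M$. These are the sets of \emph{\cite[Theorem 1.3]{cfs}}, with no restriction on the size of the hole.
\item[$(b)$] $\Omega$ is disconnected. This includes the disjoint union of a ball and an annulus, about which \emph{\cite[Question 1.7]{cfs}} asks.
\item[$(c)$] $\Omega$ is a spherical shell, deformed so that it has no continuous conformal symmetry, from which a suitable thin tunnel has been removed to make it diffeomorphic to a ball. By compactness, finitely many boundary points of the shell exclude all fields $X\neq0$, and the tunnel only has to avoid them.
\end{enumerate}
\end{examples}

Our solutions change sign, so we do not recover the positivity and the energy bound in \cite[Theorem 1.3]{cfs}. For boundaries that are only smooth, one borderline case is left undecided.

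\begin{question}
Can \eqref{eq:problem} have a nontrivial solution if $\Omega$ is conformally starshaped, but not strictly so?
\end{question}

To prove $(i)$ we work on the sphere and regard $K:=\sn\smallsetminus\Omega$ as an obstacle, which may be moved by conformal maps. If $\Omega$ is not conformally starshaped, finitely many points placed near $\partial K$ form a cage from which $K$ cannot escape. We look for a solution that concentrates at these points, among others.

Our building block is the crown of del Pino, Musso, Pacard and Pistoia \cite{dmpp}, a large bubble surrounded by a ring of small bubbles of the opposite sign. Its linearization was analyzed by means of circulant matrices by Musso and Wei \cite{mw}, whose method we follow in Section \ref{sec:ring}. Crowns were also used as building blocks in \cite{swy}. Seen from one of its small bubbles, the rest of a crown is a tiny object whose far field is that of a quadrupole. We attach several crowns to one common bubble. The strengths of the resulting quadrupoles can be prescribed through the numbers of bubbles in the rings. The key fact, Theorem \ref{thm:balanced}, is that any finite set is close to a part of a nondegenerate equilibrium of quadrupoles. Such an equilibrium keeps the cage in place.

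Section \ref{sec:setting} contains the variational setting. In Section \ref{sec:pohozaev} we prove Theorem \ref{thm:main}$(ii)$ and deduce the corollaries. Sections \ref{sec:quadrupoles} and \ref{sec:ring} treat two finite-dimensional problems. We reduce \eqref{eq:problem} to them in Sections \ref{sec:reduction} and \ref{sec:derivatives}, and prove Theorem \ref{thm:main}$(i)$ in Section \ref{sec:multiple}.

\section{The variational problem}\label{sec:setting}

We write
$$s:=N-2,\qquad\sigma:=N+2,\qquad p:=\sigma/s,\qquad f(t):=|t|^{p-1}t,\qquad F(t):=\tfrac1{p+1}|t|^{p+1}.$$
Stereographic projection and multiplication by a constant turn \eqref{eq:problem} into
\begin{equation}\label{eq:sphere}
Lv=Qf(v)\quad\text{on }\sn,\qquad L:=1-\tfrac4{Ns}\Delta,\qquad Q:=1-2\cdot\one_K .
\end{equation}
This is the Euler equation of $J_K(v):=\int(\frac12vLv-QF(v))$ on $H^1(\sn)$. Its solutions belong to $W^{2,r}$ for every $r<\infty$, by \cite{bk}.

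We multiply all volume and surface measures by one constant, chosen so that the Green function of $L$ is $G_x(\zeta):=|\zeta-x|^{-s}$. The kernel of $L-p$ is the space of first spherical harmonics. We denote the orthogonal projection onto it by $\Pi$, and set $\Pi^\perp:=1-\Pi$.

A conformal map $g$ acts by $g_*v:=|(g^{-1})'|^{s/2}v\circ g^{-1}$. Then $L(g_*v)=(g_*1)^p(Lv)\circ g^{-1}$ and $J_{gK}(g_*v)=J_K(v)$. So it suffices to solve \eqref{eq:sphere} for some conformal image of $K$. The functions $g_*1$ are the \emph{bubbles}. Let $T_{x,\mu}$ be the dilation that fixes $\pm x$ and has derivative $\mu$ at $x$. Then
\begin{equation}\label{eq:bubble}
(T_{x,\mu})_*1(\zeta)=(4\mu)^{s/2}\big(4\mu^2+(1-\mu^2)|\zeta-x|^2\big)^{-s/2}.
\end{equation}

For a conformal field $X$ we write $|X|$ for its supremum norm, and set
$$\cD_Xv:=X\cdot\nabla v+\tfrac s{2N}(\dv X)v=-\tfrac{d}{dt}\big|_{t=0}(e^{tX})_*v .$$
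Since $\Delta\dv X=-N\dv X$, differentiation gives
\begin{equation}\label{eq:div}
f(v)\cD_Xv=\dv(F(v)X),\qquad (Lv)\cD_Xv=\dv\cV_X(v),
\end{equation}
where
$$\cV_X(v):=\tfrac12v^2X-\tfrac4{Ns}\Big(\cD_Xv\,\nabla v-\tfrac12|\nabla v|^2X-\tfrac s{4N}v^2\nabla\dv X\Big).$$

\begin{lemma}\label{lem:flux}
If $LH=0$ near a closed ball $B$ centered at $x$, then the outward flux of $\cV_X(bG_x+H)$ through $\partial B$ is $b\,\cD_XH(x)$.
\end{lemma}

\begin{proof}
The flux is a quadratic form. It vanishes on $H$ by \eqref{eq:div} in $B$, and on $G_x$ by \eqref{eq:div} in $\sn\smallsetminus B$. By polarization, the mixed term is $b\langle LG_x,\cD_XH\rangle$.
\end{proof}

\section{A Poho\v{z}aev identity and a nonexistence result}\label{sec:pohozaev}

Integrating \eqref{eq:div}, we see that every solution of \eqref{eq:sphere} and every conformal field satisfy
\begin{equation}\label{eq:pohozaev}
\int_{\partial\Omega}F(v)\,X\cdot\nu=0 .
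\end{equation}
This is the Kazdan--Warner identity \cite{kw}. For dilations it is contained in \cite[Section 3]{cfs}.

\begin{proof}[Proof of Theorem \ref{thm:main}$(ii)$]
By \eqref{eq:pohozaev}, $v=0$ on $\partial K$. Testing \eqref{eq:sphere} with $\one_Kv$ gives $v=0$ in $K$. As $|\Delta v|\leq C|v|$, unique continuation yields $v\equiv0$.
\end{proof}

\begin{lemma}\label{lem:contractible}
If $\Omega$ is conformally starshaped, then it is contractible and $\partial\Omega$ is connected.
\end{lemma}

\begin{proof}
The flow $\varphi_t$ of $X$ on $\sn$ satisfies $\varphi_tK\subset K$ and $\varphi_{-t}\Omega\subset\Omega$ for $t\geq0$. If it had compact closure, then $\varphi_{t_n}\to\mathrm{id}$ for some $t_n\to\infty$. Then $K$ would be invariant and $X\cdot\nu\equiv0$.

So the flow is parabolic or loxodromic: there are points $x_\pm$ such that $\varphi_t\to x_\pm$ locally uniformly in $\sn\smallsetminus\{x_\mp\}$ as $t\to\pm\infty$. Necessarily $x_+\in K$ and $x_-\in\overline\Omega$. The backward flow deforms each compact subset of $\Omega$, within $\Omega$, into the intersection of $\Omega$ with a small ball centered at $x_-$. This intersection is contractible, and hence so is $\Omega$. Alexander duality and the Mayer--Vietoris sequence then show that $K$ and $\partial\Omega$ are connected.
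\end{proof}

\begin{proof}[Proof of Corollaries \ref{cor:analytic} and \ref{cor:topology}]
Combine Theorem \ref{thm:main} with Lemma \ref{lem:contractible}. If $\partial\Omega$ is connected and analytic, then $X\cdot\nu$ either vanishes identically or is nonzero on a dense set.
\end{proof}

\section{Equilibria of quadrupoles}\label{sec:quadrupoles}

For $y\in\rn\smallsetminus\{0\}$ and unit vectors $e,e'$, set $a:=e\cdot y/|y|$, $b:=e'\cdot y/|y|$, $c:=e\cdot e'$ and
\begin{equation}\label{eq:V}
V(y;e,e'):=\tfrac1{sN}\partial_e^2\partial_{e'}^2|y|^{-s}=|y|^{-\sigma}\big[\sigma(\sigma+2)a^2b^2-\sigma(a^2+b^2+4abc)+1+2c^2\big].
\end{equation}
A \emph{configuration} consists of distinct points $y_i\in\rn$ and unit vectors $e_i$, called axes. Given weights $q_i>0$, let
$$W:=\sum_{i<j}q_iq_jV(y_i-y_j;e_i,e_j).$$
This function is invariant under rigid motions and homogeneous of degree $-\sigma$. By a \emph{slice} we mean a local submanifold complementary to the orbits of a group. A critical point is \emph{nondegenerate modulo a group} if the kernel of the Hessian is the tangent space of its orbit.

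\begin{theorem}\label{thm:balanced}
Let $p_1,\dots,p_{n_0}\in\rn$ be distinct, $|e|=1$ and $\eta>0$. There are weights $q_1,\dots,q_n$, a configuration whose points affinely span $\rn$, and a slice $\Sigma$ through it for the group of similarities, such that
\begin{itemize}
\item[$(a)$] $|y_i-p_i|+|e_i-e|<\eta$ for $i\leq n_0$, and $|y_i|>1/\eta$ for $i>n_0$;
\item[$(b)$] the configuration is a nondegenerate critical point of $W|_\Sigma$, at which $W=0$ and $\partial W/\partial q_n\neq0$.
\end{itemize}
\end{theorem}

The configuration is built in layers. Three quadrupoles create a well, and the well holds a long chain. The field of the chain holds a symmetric array, whose field in turn holds the prescribed points.

Let $\be_1,\dots,\be_N$ be the standard basis, and let $y''\in\R^{N-2}$ denote the last $N-2$ coordinates of $y$. Recall that $\sigma\geq5$.

\subsection{Three quadrupoles and a well}

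Place two quadrupoles of weight $1$ and axis $\be_2$ at $\pm\be_2$, and a third one of axis $\be_1$ at the origin. Give the third one the weight $q_*:=(\sigma-3)2^{-\sigma-1}$. Let $\Sigma_0$ consist of the nearby configurations in which the first two points are unchanged and the third axis lies in the plane of $\be_1$ and $\be_2$. The group $O(N-2)$ acts on $\Sigma_0$.

\begin{lemma}\label{lem:three}
This configuration is a nondegenerate critical point of $W|_{\Sigma_0}$, with $W=0$ and $\partial W/\partial q_3\neq0$.
\end{lemma}

\begin{proof}
It is critical by symmetry, and $W=(\sigma-1)\big((\sigma-3)2^{-\sigma}-2q_3\big)$. Move the third point to $(d,x,d'')$ and tilt its axis by $\gamma\be_2$. Tilt the axes at $\mp\be_2$ by $(\alpha\pm\beta,0,\alpha''\pm\beta'')$. By \eqref{eq:V}, the quadratic part of $W/(2q_*)$ is
\begin{align*}
&-\tfrac12\sigma(\sigma^2-1)x^2+(\sigma-c_1)|\alpha''|^2+\big[(\sigma+2-c_1)\alpha^2-4(\sigma-1)\alpha\gamma+(\sigma-1)(\sigma-2)\gamma^2\big]\\
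&+\big[(\sigma+2-c_2)\beta^2-6\sigma\beta d+\tfrac32\sigma(\sigma+1)d^2\big]+\big[(\sigma-c_2)|\beta''|^2-2\sigma\beta''\cdot d''+\tfrac12\sigma(\sigma+1)|d''|^2\big],
\end{align*}
where $c_1:=\frac{2\sigma(\sigma-1)}{\sigma-3}>\sigma+2$ and $c_2:=\frac{2(\sigma-1)(\sigma-4)}{\sigma-3}\geq\sigma-1$. The first bracket has diagonal entries of opposite signs. Minimizing the other two in $d$ and $d''$ leaves the coefficients $\frac{(\sigma-1)(\sigma-2)}{\sigma+1}-c_2$ and $\frac{\sigma(\sigma-1)}{\sigma+1}-c_2$, which are negative.
\end{proof}

Let $U(y,e):=\sum_{i=1}^3q_iV(y-y_i;e_i,e)$ be the potential of this configuration. It is a quadratic form in $e$. Let $\bar U(y):=\min_{|e|=1}U(y,e)$ be its lowest eigenvalue.

\begin{lemma}\label{lem:well}
There is a point $y_*\in\R\be_1$ at which this eigenvalue is simple, with eigenvector $\be_1$, and
$$\bar U(y_*+y)=\bar U(y_*)+P(y)+O(|y|^3),\qquad P(y)=P_1(y\cdot\be_1)^2-P_2(y\cdot\be_2)^2-P_3|y''|^2,$$
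where $P_1>0$ and $P_2>P_3>0$.
\end{lemma}

\begin{proof}
At the point $t\be_1$, $t>0$, put $r^2:=1+t^2$, $\chi:=r^{-2}$, $\delta:=1-(\sigma+2)\chi$ and
$$\tau:=(\sigma-1)(\sigma-3)^22^{-\sigma-2}(1-\chi)^{-\sigma/2-1},\qquad\phi:=\sigma\delta+\delta^2-2+\tfrac{2(1-\delta)^2}{\sigma+2}.$$
By symmetry the form $U(t\be_1,\cdot)$ is diagonal. By \eqref{eq:V}, its entries divided by $2r^{-\sigma}$ are
\begin{gather*}
u_1=\sigma(\sigma+2)\chi(1-\chi)-\sigma+1+(1-\chi)\tau,\\
u_2=\sigma(\sigma+2)\chi^2-6\sigma\chi+3-\tfrac{(1-\chi)\tau}{\sigma-3},\qquad u_3=\dots=u_N=1-\sigma\chi-\tfrac{(1-\chi)\tau}{\sigma-3}.
\end{gather*}
The derivative of $U(t\be_1,\be_1)$ with respect to $t^2$ is $\sigma r^{-\sigma-2}(\phi-\tau)$.

For $\delta\in[0,1]$ we have $\phi'>4$, $\tau'<0$ and $0<\tau\leq\frac3{16}(\frac76)^{7/2}<\frac13$. Also $\phi(0)<0$ and $\phi(1)\geq4$. So $\phi=\tau$ at exactly one $\delta\in(0,1)$, which defines $y_*$. There $\sigma\delta\leq\frac73$. Hence $\delta\leq\frac7{15}$ and $\sigma\delta\geq\frac53+\tau$. Using $\phi=\tau$ we find
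$$u_2-u_1\geq\tfrac6{\sigma+2}-\tfrac\tau{\sigma-3}>0,\qquad u_3-u_1=(1-\chi)\big(\sigma\delta-\tfrac{\sigma-2}{\sigma-3}\tau\big)>1 .$$
This proves the first claim. By symmetry, $y_*$ is critical for $\bar U$ and $P$ is diagonal.

We measure quadratic Taylor coefficients in units of $2r^{-\sigma-2}$. First, $P_1=\sigma(1-\chi)(1-\delta)(\phi'-\tau')>1$. Next, rotate $(y_*,\be_1)$ by an angle $\varphi$ in the plane of $\be_1$ and $\be_3$, and tilt the axis by a further angle $\beta$. The rotation leaves the contribution of the two outer quadrupoles unchanged. The quadratic part of $U/(2r^{-\sigma})$ is therefore
$$(u_3-u_1)\beta^2+\tfrac{(1-\chi)\tau}{\sigma-3}\big(4\beta\varphi-(\sigma-2)\varphi^2\big).$$
Minimizing in $\beta$ gives
$$P_3=\tfrac{\sigma-2}{\sigma-3}\tau+\tfrac{4(1-\chi)\tau^2}{(\sigma-3)^2(u_3-u_1)}\in(0,1).$$
Taking $\beta=-\varphi$ instead, we see that the coefficient of $|y''|^2$ in $U(y_*+y,\be_1)$ is $\sigma\delta-\frac{2\sigma}{\sigma-3}\tau>0$. This function of $y$ is harmonic, so its coefficient of $(y\cdot\be_2)^2$ is less than $-P_1$. Since $\bar U\leq U(\cdot,\be_1)$, it follows that $P_2>P_1>1$.
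\end{proof}

\subsection{Parallel quadrupoles in an axially symmetric field}

In this subsection and the next, all axes equal $\be_1$. We write $y=(t,z)\in\R\times\R^{N-1}$ and $V(y):=V(y;\be_1,\be_1)$. The function $V$ is harmonic, $O(N-1)$-invariant and a $t$-derivative. In particular,
\begin{equation}\label{eq:invisible}
\int_\R V(t,z)\,dt=0\qquad\text{for }z\neq0 .
\end{equation}
For an even function $\mathsf g\in C_c(\R)$, let $\Psi_{\mathsf g}(y):=\int\mathsf g(t)V(y-t\be_1)\,dt$.

\begin{lemma}\label{lem:jets}
Consider finitely many distinct $O(N-1)$-orbits in $\{t>0,\ z\neq0\}$, and an invariant harmonic function defined near them. Some $\Psi_{\mathsf g}$ has the same $2$-jets as this function on these orbits.
\end{lemma}

\begin{proof}
Take a linear functional on these jets that vanishes on all $\Psi_{\mathsf g}$. Averaging it gives an invariant distribution $T$, even in $t$, supported on the orbits and their mirror images. Let $S:=|\cdot|^{-s}*T$. On the axis $\R\be_1$ we have $\partial_t^4S=0$, and hence $S=0$ because $S$ decays.

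An invariant harmonic function that vanishes on the axis vanishes near it. The orbits have codimension two, so $S$ is supported on them. As $T$ is a multiple of $\Delta S$, it annihilates every function that is harmonic near its support.
\end{proof}

By the Cauchy--Kovalevskaya theorem we may thus prescribe, on each orbit, the gradient and the traceless part of the Hessian of $\Psi_{\mathsf g}$ in the variables $(t,|z|)$.

\begin{lemma}\label{lem:array}
There are weights, an even $\mathsf g\in C_c(\R)$, and points $y_i=(t_i,z_i)$ with $z_i\neq0$, forming a critical point of
$$W_{\mathsf g}:=\sum_{i<j}q_iq_jV(y_i-y_j)+\sum_iq_i\Psi_{\mathsf g}(y_i)$$
that is nondegenerate modulo $O(N-1)$. The matrix $\sum q_iz_iz_i^T$ has distinct positive eigenvalues, and a translate of the points satisfies Theorem \ref{thm:balanced}$(a)$ with $e=\be_1$.
\end{lemma}

\begin{proof}
Translate the $p_i$, together with the ball of radius $1/\eta$ about the origin, into the open positive orthant. After a small perturbation, the $p_i$ have distinct first coordinates.

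\textbf{Step 1:} An array whose field holds the $p_i$.

By an \emph{array} we mean a finite set of pairs of points $t_i\be_1\pm r_i\be_{a(i)}$. Here $a(i)$ takes every value in $\{2,\dots,N\}$, the two points of a pair have equal weights, and the $(t_i,r_i)\in\R\times(0,\infty)$ are distinct.

Fix $R$ large, and let $\varrho_a$ be the distance to the line $R\be_a+\R\be_1$. By Lemma \ref{lem:jets} there are functions $\mathsf g_a$ such that, at every $p_i$, the $2$-jet of $\Psi_{\mathsf g_a}(\cdot+R\be_a)$ vanishes, while $\Psi_{\mathsf g_a}(\cdot-R\be_a)$ has zero gradient and Hessian $d\varrho_a^2-dt^2$. The covectors $dt,d\varrho_2,\dots,d\varrho_N$ are independent. So each $p_i$ is a nondegenerate critical point of the sum of all these functions.

By \eqref{eq:invisible}, adding to $\mathsf g_a$ a large constant on a sufficiently long interval changes this sum arbitrarily little near the $p_i$. We approximate the resulting positive densities by atomic measures. This gives an array, outside the ball, whose potential has nondegenerate critical points $p_i'$ as close to the $p_i$ as we please. This property is open.

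\textbf{Step 2:} Nondegeneracy along the orbits.

Let each point of an array move independently on its $O(N-1)$-orbit. By the reflection symmetries, the array is critical for this restriction of $W$. We claim that a generic array is nondegenerate modulo $O(N-1)$. The relevant determinant is analytic on the connected set of parameters $(t_i,r_i,q_i)$, so one example suffices.

Take all $r_i=r\to0$, with distinct $t_i$. The symmetry $z\mapsto-z$ splits the Hessian into two blocks. On the variations that destroy the antipodality of the pairs it is definite, of order $r^{-\sigma}$, because $V(0,z)=3|z|^{-\sigma}$. For antipodal pairs $(t_i,\pm r\omega_i)$, Taylor expansion gives
$$W=\mathrm{const}+r^4\sum_{i<j}c_{ij}(\omega_i\cdot\omega_j)^2+O(r^6),$$
where $c_{ij}$ is a fixed positive multiple of $q_iq_j|t_i-t_j|^{-\sigma-4}$. The quadratic part of this sum is
$$-\sum_{a(i)=a(j)}c_{ij}|\dot\omega_i-\dot\omega_j|^2+\sum_{a(i)\neq a(j)}c_{ij}\big(\dot\omega_i\cdot\be_{a(j)}+\dot\omega_j\cdot\be_{a(i)}\big)^2 .$$
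On the kernel of the first term, the second one vanishes only on the infinitesimal rotations. So the form is nondegenerate modulo rotations once the $t_i$ with equal $a(i)$ are close enough to each other. This proves the claim.

We perturb the array of Step 1 so that it has this property, so that $\sum q_iz_iz_i^T$ has distinct eigenvalues, and so that its orbits contain no $p_i'$.

\textbf{Step 3:} Conclusion.

Translate everything into $\{t>0\}$. Use Lemma \ref{lem:jets} to choose $\Psi_{\mathsf g}$ with zero $2$-jet at the $p_i'$, and with the gradients that make the array critical for $W_{\mathsf g}$. On the orbits of the array, let its traceless Hessian be a large multiple of $dt^2-d|z|^2$. By Step 2, the array is then nondegenerate modulo $O(N-1)$ in all variables.

Finally, add points of small weight at the $p_i'$. Divide their equations by this weight and apply the implicit function theorem on a slice.
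\end{proof}

\subsection{A chain that generates the field}

\begin{lemma}\label{lem:chain}
For suitable weights, the function
$$W_P:=\sum_{i<j}q_iq_jV(y_i-y_j)+\sum_iq_iP(y_i)$$
has a critical point that is nondegenerate modulo $O(N-2)$. Its points affinely span $\rn$. After a similarity preserving the direction $\be_1$, they satisfy Theorem \ref{thm:balanced}$(a)$ with $e=\be_1$.
\end{lemma}

\begin{proof}
By rescaling the weights, we may replace $P$ by $\varkappa P$ for any $\varkappa>0$. Take $\mathsf g,q_i,y_i$ from Lemma \ref{lem:array}. Multiplying $\mathsf g$ and the $q_i$ by a common factor, we assume that $\mathsf g$ is small. Let $\mathsf m$ be the even function, close to $1$, determined by
$$\mathsf m(x)^{\frac{\sigma-1}{\sigma+1}}=1+\mathsf g\Big(\int_0^x\mathsf m^{\frac2{\sigma+1}}\Big).$$
Let $\Lambda\to\infty$ and $M:=\lfloor\Lambda^{2\sigma/3}\rfloor$.

\textbf{Step 1:} The chain and its field.

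Consider points $t_j\be_1$, with $t_{-M}<\dots<t_M$, of weights $m_j:=\mathsf m(j/\Lambda)$. As for Moulton's collinear configurations \cite{m}, $W_{\varkappa P}$ is strictly convex and proper in these variables. Its minimizer satisfies $t_{-j}=-t_j$ and
$$\mathsf f_l:=\sum_{i\leq l<j}m_im_j(t_j-t_i)^{-\sigma-1}=c_0\varkappa\sum_{j>l}m_jt_j,$$
with a constant $c_0>0$. Changing $\varkappa$ dilates the minimizer. We choose $\varkappa$ so that $\mathsf f_0=\zeta_0:=\sum_{j\geq1}j^{-\sigma}$. Note that $\zeta_0<1.04$.

Since $\mathsf f_l\leq\mathsf f_0$, the gaps $\gamma_l:=t_{l+1}-t_l$ satisfy $m_lm_{l+1}\gamma_l^{-\sigma-1}\leq\zeta_0$. It follows that $\varkappa\leq CM^{-2}$, that $\mathsf f_0-\mathsf f_l\leq C\varkappa t_l^2$, and that nonadjacent pairs contribute at most $\frac1{10}$ to $\mathsf f_l$. So $\gamma_l\leq C$ as long as $|t_l|\leq c\varkappa^{-1/2}$. As $\mathsf f_M=0$, we conclude that $\varkappa\asymp M^{-2}$ and that $\gamma_l\asymp1$ for $|l|\leq cM$. For every gap we have $c/M\leq\mathsf f_l\leq C\gamma_l^{1-\sigma}$, and therefore
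\begin{equation}\label{eq:gaps}
\gamma_l^\sigma\leq CM^{5/4}.
\end{equation}

Now let $l/\Lambda\to x$, and pass to a limit of the gaps around $l$. We obtain a doubly infinite chain with constant weight $\mathsf m(x)$ and with $\mathsf f\equiv\zeta_0$. The supremum $a$ and the infimum $b$ of $\mathsf m(x)^2\gamma^{-\sigma-1}$ along this chain satisfy
$$a+(\zeta_0-1)b\leq\zeta_0\leq b+(\zeta_0-1)a.$$
Hence $a=b=1$, that is, $\gamma_l\to\mathsf m(x)^{2/(\sigma+1)}$. So the measures with masses $m_j/\Lambda$ at $t_j/\Lambda$ converge locally to $(1+\mathsf g)\,dt$. By \eqref{eq:invisible} and the lower bound for the gaps,
\begin{equation}\label{eq:field}
\Lambda^{\sigma-1}\sum_jm_jV(\Lambda y-t_j\be_1)\to\Psi_{\mathsf g}(y)\qquad\text{in }C^\infty_{\rm loc}(\{z\neq0\}).
\end{equation}

\textbf{Step 2:} The chain is nearly rigid.

Displace the points of the chain by $\xi_j\in\rn$, and set
$$\|\xi\|^2:=\sum_{i<j}\frac{|\xi_i-\xi_j|^2}{|t_i-t_j|^{\sigma+2}}+M^{-2}\sum_j|\xi_j|^2 .$$
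On the axis, $\nabla^2V=V_{tt}\,\mathrm{diag}(1,-\frac1{N-1},\dots,-\frac1{N-1})$ with $V_{tt}>0$. By Lemma \ref{lem:well}, $\nabla^2P$ has the same signs. So the Hessian of the chain is invertible in this norm, uniformly in $\Lambda$.

Consider the ball $\|\xi\|\leq CM^{1/2}\Lambda^{1-\sigma}$. There, by \eqref{eq:gaps},
$$|\xi_{l+1}-\xi_l|^2\gamma_l^{-2}\leq CM^{9/4}\Lambda^{2-2\sigma}\leq C\Lambda^{2-\sigma/2}\to0,$$
so the Hessian changes only by $o(1)$.

Add the points $\Lambda y_i$ with weights $\Lambda q_i$, where $(y_i)$ varies near the critical orbit of Lemma \ref{lem:array}. Their interaction with the chain is $\mathcal C:=\Lambda\sum q_im_jV(\Lambda y_i-t_j\be_1-\xi_j)$. We have $|\xi_j|\leq M\|\xi\|$ for all $j$. The one-dimensional Sobolev inequality gives $|\xi_j|\leq CM^{1/2}\|\xi\|$ for $|j|\leq cM$. Hence
$$\|\partial_\xi\mathcal C\|\leq CM^{1/2}\Lambda^{1-\sigma},\qquad\|\partial_\xi^2\mathcal C\|\leq CM\Lambda^{-\sigma}\to0,$$
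and the same bounds hold for the $y$-derivatives of these quantities. The contraction principle gives a nondegenerate critical point $\xi(y)$ in the ball. Replacing $\xi=0$ by $\xi(y)$ changes the total energy by $O(M\Lambda^{2-2\sigma})$ in $C^2$.

\textbf{Step 3:} Conclusion.

Up to an additive constant, $\Lambda^{\sigma-2}$ times the resulting function of $(y_i)$ is
$$W_\Lambda+\varkappa\Lambda^{\sigma+1}\sum_iq_iP(y_i)+O(\Lambda^{-\sigma/3})\qquad\text{in }C^2.$$
The whole expression is $O(N-2)$-invariant. The function $W_\Lambda$ is $O(N-1)$-invariant and tends to $W_{\mathsf g}$, by \eqref{eq:field}. The factor $\varkappa\Lambda^{\sigma+1}\asymp\Lambda^{1-\sigma/3}$ tends to zero and dominates the remainder.

We eliminate the variables normal to the nondegenerate critical orbit of $W_\Lambda$. Modulo $O(N-2)$, this orbit is a sphere $\mathbb S^{N-2}$. On it, $\sum q_iP(y_i)$ is a constant plus $(P_3-P_2)\sum q_i(z_i\cdot\omega)^2$. This is a Morse function of $\omega$, so its critical points persist and remain nondegenerate. The chain stays at distance $o(\Lambda)$ from the axis, except for points at distance at least $cM\gg\Lambda$ from the origin. So property $(a)$ is preserved.
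\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:balanced}]
We may take $e=\be_1$. Let $b\in\Sigma_0$, and let the third weight be close to $q_*$. The nondegenerate critical point $y_*$ of $\bar U$ continues to a point $y_*(b)$, with quadratic part $P_b$.

Take the weights $q_i$ of Lemma \ref{lem:chain}, and let $(y_i)$ range over a slice for $O(N-2)$ through the critical point found there. For small $t>0$, add quadrupoles of weights $t^{\sigma+2}q_i$ at $y_*(b)+ty_i$. Let their axes be tilted by $t\beta_i$ from the lowest eigenvector of $U$ at these points. Then
$$W=W(b)+t^{\sigma+2}\bar U(y_*(b))\sum q_i+t^{\sigma+4}\Big(W_{P_b}(y)+\sum q_i\mathcal Q_b(\beta_i)+O(t)\Big),$$
where $\mathcal Q_b$ is a positive definite quadratic form and the remainder is smooth.

Divide the equations for $(y,\beta)$ by $t^{\sigma+4}$. Lemmas \ref{lem:three} and \ref{lem:chain} and the implicit function theorem give a nondegenerate critical point. Its value and the derivative of this value with respect to the third weight are close to those in Lemma \ref{lem:three}. So a small change of that weight makes the value zero. A similarity and a relabeling complete the proof.
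\end{proof}

\section{A ring of bubbles}\label{sec:ring}

Let $k$ be large. We represent indices modulo $k$ in $(-k/2,k/2]$, and set
$$\vt_j:=\tfrac{2\pi j}k,\qquad\ell_j:=2|\sin\tfrac{\vt_j}2|,\qquad A_m:=\sum_{j\neq0}\ell_j^{-s}\cos m\vt_j,\qquad C_m:=\sum_{j\neq0}\ell_j^{-s-2}(1-\cos m\vt_j).$$
Then $A_0\sim ck^s$ if $N\geq4$, and $A_0\sim ck\log k$ if $N=3$.

Let $\cX$ be the space of all $h=(\alpha_j,\xi_j)_j$, with $\alpha_j\in\R$ and $\xi_j=(t_j,z_j)\in\R\times\R^{N-1}$, such that $\xi_0=0$ and $\sum z_j\sin\vt_j=0$. Define
\begin{gather*}
\|h\|^2:=\sum_j\big(\alpha_j^2+|\xi_j|^2+k^2|\xi_{j+1}-\xi_j|^2\big),\qquad x_j:=\big(\sqrt{1-|z_j|^2}\,e^{\ii(\vt_j+t_j)},z_j\big)\in\sn,\\
E(h):=\sum_je^{\alpha_j}-\frac1{A_0}\sum_{i<j}e^{\alpha_i+\alpha_j}|x_i-x_j|^{-s}.
\end{gather*}
Then $E'(0)=0$. For every $l\neq0$ we have
\begin{equation}\label{eq:quotients}
\sum_j\ell_l^{-2}|\xi_{j+l}-\xi_j|^2\leq C\|h\|^2 .
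\end{equation}
The ratio $|x_i-x_j|/\ell_{i-j}$ is a smooth function of $\xi_j$ and $(\xi_i-\xi_j)/\ell_{i-j}$, with uniform bounds. Hence $E''$ and $E'''$ are bounded on a fixed small ball of $(\cX,\|\cdot\|)$, uniformly in $k$.

Let $\cH:=E''(0)$. A hat denotes the unitary discrete Fourier transform.

\begin{lemma}\label{lem:ring}
There are a Hilbert norm $\|\cdot\|_*$ on $\cX$ and an orthogonal splitting $h=h_++h_-$ such that $\cH[h,h]=\|h_+\|_*^2-\|h_-\|_*^2$ and
$$\frac{\|h\|^2}{\log k}+\sum_m\Big(\frac{|\hat\alpha_m-\ii m\hat t_m|^2}{1+m^2}+|\hat z_m|^2\Big)\leq C\|h\|_*^2 .$$
\end{lemma}

\begin{proof}
\textbf{Step 1:} Diagonalization.

Put $d_i:=A_i-A_{i+1}$. We claim that $d_i\geq0$ for $0\leq i\leq\frac{k-1}2$. This is clear for $s=0$. For $s=1$ it follows from $d_i=\cot\frac{(2i+1)\pi}{2k}$. In general, $(d_i)$ is odd about $-\frac12$ and about $\frac{k-1}2$, and minus its second difference is the same sequence for $s-2$. So the claim follows by induction and concavity. In particular, $C_m$ is nondecreasing for $0\leq m\leq k/2$.

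For $1\leq m\leq k/2$ let
$$b_m:=\sum_{i=0}^{m-1}d_i\,\frac{2i+1}{2m},\qquad e_m:=\sum_{i=0}^{m-1}d_i\Big(\frac{2i+1}{2m}\Big)^2,\qquad R_m:=\frac{s(s+1)C_m-\frac{s^2}4(A_0-A_m)}{m^2},$$
and extend these evenly in $m$. The formulas for the Dirichlet and Fej\'er kernels and summation by parts give
$$\sum_{j\neq0}\frac{\sin\vt_j\sin m\vt_j}{\ell_j^{s+2}}=m(A_m+b_m),\qquad R_m=\tfrac{s(s+1)}2(A_m+2b_m-e_m)-\tfrac{s(s-1)}{8m^2}(A_0-A_m).$$
Write $\tau_m:=\ii m\hat t_m$. Differentiating $E$ twice, we obtain
$$A_0\cH[h,h]=\sum_m\Big(-A_m|\hat\alpha_m|^2+2s(A_m+b_m)\mathrm{Re}(\hat\alpha_m\bar\tau_m)-R_m|\tau_m|^2+s(C_m-C_1)|\hat z_m|^2\Big).$$

\textbf{Step 2:} The variables $z$.

For $m\geq1$, keeping only the terms with $|j|\leq k/(2m)$ gives $C_m\geq c\max\{m^2k^s,m^{3/2}A_0\}$. Moreover, $C_1=A_0/2$ and $C_2=A_0+A_1\geq2C_1$. Hence
\begin{equation}\label{eq:normal}
|C_m-C_1|\geq c\max\{(1+m^2)k^s,\,(1+|m|)^{3/2}A_0\}\qquad\text{if }|m|\neq1 .
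\end{equation}

\textbf{Step 3:} The variables $\alpha$ and $t$.

We show that, for $m\geq1$,
\begin{equation}\label{eq:det}
\Delta_m:=s^2(A_m+b_m)^2-A_mR_m\geq ck^s(k^s+|A_m|).
\end{equation}
As $A_0-A_m\leq4C_m$, we have $R_m\geq sC_m/m^2\geq ck^s$. Therefore
$$\Delta_m\geq\begin{cases}\frac{s(s-1)}2(A_m+b_m)^2+\frac{s(s+1)}2(b_m^2+A_me_m)&\text{if }A_m\geq0,\\[2pt]
s^2(A_m+b_m)^2+ck^s|A_m|&\text{if }A_m<0.\end{cases}$$
If $s=1$, the formula for $d_i$ gives $b_m\asymp e_m\asymp k$, and \eqref{eq:det} follows. If $s\geq2$, then $A_0-A_i\leq CA_0i/k$. So, when $A_m\leq A_0/2$, the indices $ck\leq i<m$ contribute at least $A_0/4$ to $\sum d_i$, and $b_m\geq cA_0$. Thus $|A_m|+b_m\geq ck^s$ for all $m$, and \eqref{eq:det} follows again.

Now use the variables $\varsigma_m:=\hat\alpha_m-\tau_m$ and $\tau_m$. For $s=1$ the $m$-th block becomes
$$-A_m|\varsigma_m|^2+2b_m\mathrm{Re}(\varsigma_m\bar\tau_m)+e_m|\tau_m|^2.$$
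For $s\geq2$ all its entries are $O(k^s)$. For $m=0$ it is $-A_0\hat\alpha_0^2$. For $m=k/2$, where $\hat\alpha_m$ and $\hat t_m$ are real, it is $b_m\hat\alpha_m^2-R_m|\tau_m|^2$ with $b_m=-A_m\asymp k^s$. By \eqref{eq:det}, $\cH$ and its inverse are uniformly bounded with respect to the squared norm
$$A_0^{-1}\sum_m\big((k^s+|A_m|)|\varsigma_m|^2+k^s|\tau_m|^2+|C_m-C_1||\hat z_m|^2\big).$$

This norm satisfies the stated inequality. Indeed, $A_0\leq Ck^s\log k$ and $A_0\leq|A_m|+C|m|k^s$. The modes that it omits are controlled by the constraints defining $\cX$, which give $|\hat t_0|\leq\sum_{m\neq0}|\hat t_m|$ and $|\hat z_{\pm1}|\leq\sum_{|m|\neq1}|\hat z_m|$; use \eqref{eq:normal} and the Cauchy--Schwarz inequality. Finally, let $\|\cdot\|_*^2$ be the absolute value of $\cH$ with respect to this norm.
\end{proof}

\section{The finite-dimensional reduction}\label{sec:reduction}

From now on $\Omega$ is not conformally starshaped.

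\subsection{The cage}

Project stereographically from a point of $\Omega$, so that $K$ becomes a compact subset of $\rn$. We write $\nn$ for the outer normal of $K$ and of its images. Let $\mathfrak z$ be a complement, in the space of conformal fields, of those tangent to $\partial K$. By assumption, $Z\cdot\nn$ changes sign for every nonzero $Z\in\mathfrak z$. By compactness, there are distinct points $p_1^0,\dots,p^0_{n_0}\in\partial K$ and a norm on $\mathfrak z$ such that $\max_i(Z\cdot\nn)(p_i^0)\geq2|Z|$. Fix a unit vector $e$ with $e\cdot\nn(p_i^0)\neq0$ for all $i$.

Let $d(y,Z)$ be the signed distance from $y$ to $e^ZK$, and let $p_i:=p_i^0+\delta\nn(p_i^0)$. Suppose that $|Z|\leq\delta$ and $|y_i-p_i|\leq\delta^2$. Then $d(y_i,Z)-\delta$ and $\partial_Zd(y_i,Z)[Z]$ both equal $-(Z\cdot\nn)(p_i^0)+O(\delta^2)$. So we can fix $\delta>0$ such that, for these $Z$ and $y_i$,
\begin{equation}\label{eq:cage}
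\begin{gathered}
d(y_i,0)>\tfrac\delta2,\qquad\min_id(y_i,Z)<-\tfrac\delta2\ \text{ if }|Z|=\delta,\\
\partial_Zd(y_i,Z)[-Z]\geq\tfrac\delta4\ \text{ if }d(y_i,Z)\leq\tfrac\delta2 .
\end{gathered}
\end{equation}
We also require that $|e\cdot\nabla_yd(y_i,Z)|\geq c>0$ and $\frac12|K|\leq|e^ZK|\leq2|K|$.

Apply Theorem \ref{thm:balanced} to these $p_i$ and $e$, with $\eta$ small. Let $\kappa>0$ be a small number, to be fixed in Section \ref{sec:multiple}. Change $q_n$ slightly so that the critical value of $W|_\Sigma$ becomes $-\frac N\sigma\kappa|K|$. The Morse lemma with parameters gives coordinates $\omega=(\omega_+,\omega_-)$ on $\Sigma$, with bounds independent of $\kappa$, in which
\begin{equation}\label{eq:morse}
-W=\tfrac N\sigma\kappa|K|+|\omega_+|^2-|\omega_-|^2 .
\end{equation}
We denote the corresponding points and axes by $y_\iota,e_\iota$, for $\iota=1,\dots,n$.

\subsection{The parameters}

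Let $k\to\infty$, and set
$$k_\iota:=\lfloor kq_\iota^{-1/N}\rfloor,\qquad\fq(k):=\tfrac12A_0^{-2N/s}\sum_{j\neq0}\ell_j^{-N},\qquad\theta:=k^{-\frac1{N+1}}.$$
Then $\fq(k_\iota)/\fq(k)\to q_\iota$. Define $\eps$ and $\mathcal E$ by
\begin{equation}\label{eq:eps}
\mathcal E:=sN\fq(k)^2\eps^{-\sigma}=2F(1)\eps^N/\kappa .
\end{equation}

We write $a\lesssim b$, or $a=\tilde O(b)$, if $|a|\leq C(\log k)^Cb$. We write $a\approx b$ if $a\lesssim b\lesssim a$. The symbols $C$, $O$ and $\asymp$ hide no logarithms. Note that
$$\eps\approx(k\theta)^{-1}=\theta^N\qquad\text{and}\qquad k^{-1}\leq\theta^4 .$$

Our parameters are $\omega$, $\lambda$, $Z$ and, for each $\iota$, an element $h^\iota$ of the space $\cX$ with $k_\iota$ in place of $k$. They satisfy
\begin{equation}\label{eq:box}
|\omega_\pm|\leq\kappa^{2/3},\qquad\tfrac12\leq\lambda\leq2,\qquad|Z|\leq\delta,\qquad\|h^\iota_\pm\|_*\leq\theta^{1/2}.
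\end{equation}
Let $\pi:\rn\to\sn$ be an inverse stereographic projection whose differential at $0$ is an isometry. Put
$$\cK:=\pi(\eps\lambda e^ZK),\qquad\bar y_\iota:=\pi(\eps\lambda y_\iota),\qquad Q:=1-2\cdot\one_{\cK}.$$

We now place a crown at each $\bar y_\iota$. We omit the index $\iota$ and use the notation of Section \ref{sec:ring}, with $k_\iota$ in place of $k$. Let $a_*$ be a number with $a_*A_0\to1$, to be specified in Lemma \ref{lem:Phi}. Define
$$\rho:=A_0^{-1/s}\approx k^{-1},\qquad a_j=(4\mu_j)^{s/2}:=a_*e^{\alpha_j},\qquad T_j:=T_{x_j,\mu_j},\qquad U_j:=(T_j)_*1 .$$
The balls $B_j$ of radius $\rho/4$ about the $x_j$ are disjoint. Let $B_{\rm c}$ be the complement of their union.

Let $\mathcal R$ be a rotation that sends $-x_0$ to $\bar y_\iota$, and the tangent of the circle $\{z=0\}$ at $-x_0$ to the direction $d\pi(e_\iota)$. We take it to depend smoothly on these data. The crown consists of a center and $k_\iota-1$ ring bubbles, given by the maps
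$$g_{\rm c}:=\mathcal RT_0^{-1},\qquad g_j:=g_{\rm c}T_j\quad(j\neq0).$$
Their signs are $u_{\rm c}:=-1$ and $u_j:=1$, and their \emph{cells} are $g_{\rm c}B_{\rm c}$ and $g_{\rm c}B_j$.

There is one more bubble, common to all crowns. It has $g_{\rm o}:=\mathrm{id}$ and $u_{\rm o}:=1$, and its cell is the rest of the sphere. To work \emph{in the frame of a crown} means to apply $g_{\rm c}^{-1}$ to everything. In that frame the common bubble is $U_0$, and it completes the ring.

Let $\cB$ be the set of parameters that satisfy \eqref{eq:box} and
\begin{equation}\label{eq:wall}
\text{the signed distance from $g^\iota_{\rm c}(x_{\pm1})$ to $\cK$ is at least $\theta/k$, for all $\iota\leq n_0$.}
\end{equation}
All estimates below are uniform on a neighborhood of $\cB$.

We record some geometric facts. By \eqref{eq:bubble},
\begin{equation}\label{eq:geometry}
U_j(\zeta)\asymp\frac{\rho^s}{(\rho^2+|\zeta-x_j|)^s},\qquad|T_j^{-1}\zeta+x_j|\asymp\frac{\rho^2|\zeta+x_j|}{\rho^2+|\zeta-x_j|}.
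\end{equation}
Hence $\sum_{i\neq j}U_i\leq C$ in $B_j$ and $\sum_iU_i\leq C$ in $B_{\rm c}$. Also $\int_{B_j}U_j\leq C|B_j|$.

The cells of a crown lie within $C\rho$ of $\bar y_\iota$. At distance $r\geq C\rho$ from $\bar y_\iota$, the sum of its bubbles is $O((\rho/r)^s)$. So, on the cells of one crown, the other crowns are negligible compared with the common bubble.

In normal coordinates at $\bar y_\iota$, the points $g_{\rm c}(x_{\pm1})$ are the ends of a segment of length $l\asymp k\rho^2$, whose direction tends to $e_\iota$. The point $\bar y_\iota$ and the points $g_{\rm c}(x_j)$, $|j|\geq2$, lie within $o(l)$ of the middle half of this segment. For $\iota\leq n_0$ the axis $e_\iota$ is transversal to $\partial\cK$, so \eqref{eq:wall} keeps these points at distance at least $cl$ from $\cK$. Thus, in the frame of any crown,
\begin{equation}\label{eq:obstacle}
\cK\subset B(x_0,C/k),\qquad\mathrm{dist}(x_{\pm1},\cK)\gtrsim\theta/k,\qquad\mathrm{dist}(x_j,\cK)\geq c/k\quad(|j|\geq2).
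\end{equation}

\subsection{The projected equation}

In this subsection $i$ and $j$ run over all the bubbles. Let $D_j$ be the preimage under $g_j$ of the $j$-th cell, and let $Q_j:=Q\circ g_j$. We look for $v=\sum_j(g_j)_*w_j$, where
\begin{equation}\label{eq:system}
w_j=-\Pi o_j+\Pi^\perp L^{-1}\big[\one_{D_j}Q_jf(w_j+o_j)\big],\qquad o_j:=\sum_{i\neq j}(g_j^{-1}g_i)_*w_i .
\end{equation}

\begin{lemma}\label{lem:system}
For large $k$, \eqref{eq:system} has a unique solution with $\max_j\|w_j-u_j\|_\infty$ small. It depends continuously on the parameters. The $w_j$ are bounded in $C^{1,3/4}$, and
$$\|w_j-u_j\|_{C^1}\lesssim\begin{cases}k^{-1}&\text{for ring bubbles with }|j|\geq2,\text{ and for centers if }N\geq4,\\ \eps&\text{for }j=\pm1\text{ and }j={\rm o}.\end{cases}$$
For centers with $N=3$, this norm is $o(1)$.
\end{lemma}

\begin{proof}
Put $S_j:=\sum_{i\neq j}(g_j^{-1}g_i)_*1$ and $m_j:=\one_{\sn\smallsetminus D_j}+\one_{D_j}S_j+\one_{g_j^{-1}\cK}$. We estimate these functions by \eqref{eq:geometry}, \eqref{eq:obstacle} and the identity $\int U_j^pG_x=U_j(x)$.
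\begin{itemize}
\item For a ring bubble, $\|S_j\|_1\leq C\rho^s$. The first two terms of $m_j$ are at most $C\min\{1,(\rho/r)^s\}$, where $r$ is the distance to $-x_j$. The set $g_j^{-1}\cK$ has diameter $\tilde O(k^{-1})$ if $|j|\geq2$, and $\tilde O(\eps)$ if $j=\pm1$.
\item For the common bubble the same holds, with $r$ the distance to the nearest $\bar y_\iota$. Here $\cK$ has diameter $O(\eps)$.
\item For a center, $\|S_{\rm c}\|_1\leq Ck\rho^s$. The first two terms of $m_{\rm c}$ are at most $C\min\{1,\sum U_i\}$, and $g_{\rm c}^{-1}\cK$ has diameter $O(k^{-1})$.
\end{itemize}
In particular, the $m_j$ are uniformly bounded and tend to zero in $L^1$. With $\phi_j:=w_j-u_j$, the system reads
$$(1-p\Pi^\perp L^{-1})\phi_j=-\Pi o_j+\Pi^\perp L^{-1}\big[O(m_j)+O(\phi_j^2)\big].$$
The operator on the left is invertible on $C^0(\sn)$. The right side has Lipschitz constant $o(1)+O(\max\|\phi_i\|_\infty)$ in the norm $\max\|\phi_i\|_\infty$. So the contraction principle applies.

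The $Lw_j$ are bounded, which gives the $C^{1,3/4}$ bound. Green's representation gives
$$\|\phi_j\|_{C^1}\leq C\|S_j\|_1+C\sup_x\int|x-\zeta|^{1-N}m_j(\zeta)\,d\zeta,$$
and the stated estimates follow from the list above.
\end{proof}

By construction,
\begin{equation}\label{eq:projected}
Lv-Qf(v)=\sum_jY_j,\qquad Y_j:=((g_j)_*1)^p\,\Xi_j\circ g_j^{-1},\qquad\Pi\,(g_j^{-1})_*v=0,
\end{equation}
where the $\Xi_j$ are uniformly bounded first spherical harmonics. Thus $v$ is a constrained critical point of $J_\cK$. The $j$-th constraint depends only on the bubble $(g_j)_*1$. Let $I:=J_\cK(v)$.

\begin{lemma}\label{lem:reduction}
The function $I$ extends locally to a conformally invariant $C^1$ function of the bubbles and of the conformal image $\cK$ of $K$. If the $j$-th bubble, respectively $\cK$, is moved by a conformal field $X$, then
\begin{equation}\label{eq:variation}
\dot I=-\int Y_j\,\cD_Xv,\qquad\text{respectively}\qquad\dot I=2\int_{\partial\cK}F(v)X\cdot\nn .
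\end{equation}
At a critical point of $I$ in $\cB$, the function $v$ solves $Lv=Qf(v)$.
\end{lemma}

\begin{proof}
Suppose that $(\dot v,\dot\Xi)$ solves the linearization of \eqref{eq:projected}. Put
$$\dot w_j:=L^{-1}\big[\dot\Xi_j+\one_{D_j}Q_jf'(w_j+o_j)(g_j^{-1})_*\dot v\big].$$
Then $\dot v=\sum(g_j)_*\dot w_j$, and $(\dot w_j)$ solves the linearization of \eqref{eq:system}. So it vanishes. The linearization of \eqref{eq:projected} is Fredholm of index zero, hence invertible. The implicit function theorem, applied in a frame in which $\cK$ is fixed, gives the extension.

Differentiating the constraints gives the first formula in \eqref{eq:variation}. Moving $\cK$ by $X$ is equivalent to moving all bubbles by $-X$. So the second formula follows from the first one and \eqref{eq:div}.

For each crown, $(\bar y_\iota,e_\iota,h^\iota)$ are local coordinates for its $k_\iota$ bubbles. Indeed, $(\bar y_\iota,\alpha_0)$ determines the center, and the variations of $e_\iota$ supply the rotations excluded by $\sum z_j\sin\vt_j=0$. The rotation fields of $\sn$, rescaled by $\eps$, converge to the Killing fields of $\rn$. Hence our parameters describe a slice for the conformal group, and a critical point in $\cB$ is critical for the extension.

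At such a point, $\int\Xi_j\cD_X(w_j+o_j)=0$ for all $j$ and $X$. Take $X=\nabla\Xi_j$, for which $\cD_X1=-\frac s2\Xi_j$. Since $w_j+o_j\to u_j$ in $L^1$, integration by parts gives $\Xi_j=0$.
\end{proof}

On $\partial\cK$ we have $|v|\lesssim1+\sum_{\iota,\pm}(k|\zeta-g^\iota_{\rm c}(x_{\pm1})|)^{-s}$. At distance comparable to $\theta/k$ from one of these points its bubble dominates, so that $v\approx\theta^{-s}$. Therefore
\begin{equation}\label{eq:pressure}
\int_{\partial\cK}F(v)\lesssim k^{-s},\qquad\text{and}\qquad\int_{\partial\cK\cap B(\bar y_\iota,C\rho)}F(v)\approx k^{-s}\ \text{ if equality holds in \eqref{eq:wall} for }\iota.
\end{equation}

\section{The derivatives of the reduced energy}\label{sec:derivatives}

\subsection{Deforming a crown}

We work in the frame of a crown. Put $\Phi:=-w_{\rm c}$, and let $v^\iota$ be the part of $v$ contributed by the bubbles of this crown. We first choose $a_*$.

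\begin{lemma}\label{lem:Phi}
There is a number $a_*$, depending only on $k_\iota$, such that $a_*A_0\to1$ and the function $\phi:=\Phi/(a_*A_0)-1$ satisfies
$$\sum_j\big(\phi(x_j)^2+|\nabla\phi(x_j)|^2\big)=o(\theta).$$
\end{lemma}

\begin{proof}
For $N\geq4$, take $a_*:=1/A_0$ and use Lemma \ref{lem:system}.

Let $N=3$. Consider a regular $k_\iota$-gon $(x_i')$ on a great circle, and let $aA_0\in[\frac12,2]$. Solve the single equation \eqref{eq:system} for the center, with $Q=1$, with $o':=a\sum G_{x_i'}$, and with the cell $D'$ determined by the $x'_i$. Call the solution $-\Phi'$. By symmetry, $\nabla\Phi'(x_i')=0$, and $\Phi'(x_i')=1+o(1)$ does not depend on $i$. The intermediate value theorem gives $a=a_*$ with $\Phi'(x_i')=a_*A_0$.

Fix $j$, and rotate the polygon so that $x_j'=x_j$ and $|x_i-x_i'|\leq C|\xi_i-\xi_j|+C\ell_{i-j}|\xi_j|$. The difference $\psi:=\Phi'-\Phi$ satisfies
$$\psi-\Pi^\perp L^{-1}(\mathsf V\psi)=-\Pi(o_{\rm c}-o')+\Pi^\perp L^{-1}\mathsf r .$$
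Here $\mathsf V$ is bounded and tends to $p$ in measure, so the operator on the left is uniformly invertible on $L^{12}$. We have $|\mathsf r|\leq C|o_{\rm c}-o'|$ on $(D_{\rm c}\cap D')\smallsetminus\cK$, and $|\mathsf r|\leq C$ elsewhere. As $L^{-1}$ maps $L^{4/3}$ into $L^{12}$, Green's representation gives
$$|\psi(x_j)|+|\nabla\psi(x_j)|\leq C\Big(\|o_{\rm c}-o'\|_1+\|\mathsf r\|_{4/3}+\int|\zeta-x_j|^{-2}|\mathsf r|\Big).$$

The balls about the $x_i$ and $x_i'$, and the set $\cK$, contribute $\tilde O(k^{-1})$ to the right side. So does $o_{\rm c}-\sum a_iG_{x_i}$, by Lemma \ref{lem:system}. For the rest we use $\|G_x-G_{x'}\|_{4/3}\leq C|x-x'|$ and, for $i\neq j$,
$$\int|\zeta-x_j|^{-2}G_{x_i}\leq C\ell_{i-j}^{-1/2},\qquad\int|\zeta-x_j|^{-2}|G_{x_i}-G_{x_i'}|\leq C\frac{|x_i-x_i'|}{\ell_{i-j}}.$$
This yields
$$|\phi(x_j)|+|\nabla\phi(x_j)|\leq\frac C{k\log k}\sum_{i\neq j}\Big(\frac{|\alpha_i|}{\ell_{i-j}^{1/2}}+\frac{|\xi_i-\xi_j|}{\ell_{i-j}}+|\xi_j|\Big)+\tilde O(k^{-1}).$$
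By \eqref{eq:quotients} and Minkowski's inequality, the $\ell^2$ norm of the right side is at most $C\|h\|/\log k+\tilde O(k^{-1/2})$. Finally, $\|h\|^2\leq C\theta\log k$ by Lemma \ref{lem:ring}.
\end{proof}

Write $v=\sum_j(T_j)_*\tilde w_j-\Phi$, where the sum runs over the whole ring. Here $\tilde w_j:=w_j$ for $j\neq0$, while $\tilde w_0$ collects the common bubble and the other crowns. Define
$$b_j:=a_j\tilde w_j(-x_j)=:a_*e^{\beta_j},\qquad H_j:=\sum_{i\neq j}b_iG_{x_i}-\Phi .$$
By Lemma \ref{lem:system}, $\|\beta-\alpha\|_{\ell^2}\lesssim\theta$. The monopole and dipole moments of the crowns, as seen from the common bubble, are measured by
$$\fm:=\max_\iota\big(|H_0(x_0)|+k^{-1}|\nabla H_0(x_0)|\big)\lesssim1 .$$
We also set $\fe:=\theta^2\fm+\theta^4$ and $\fe_j:=k^{-7/4}+\fe\,(1+|j|)^{-2}$.

\begin{lemma}\label{lem:force}
Let $X$ be a conformal field in the frame of a crown. If $j\neq0$, let it move the $j$-th bubble. If $j=0$, let it move the common bubble, the other crowns and $\cK$. Then
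$$\dot I=-b_j\cD_XH_j(x_j)+\tilde O\big(k^{-s}\fe_j(|X|+k|X(x_j)|)\big).$$
\end{lemma}

\begin{proof}
\textbf{Step 1:} Expansion of $v$.

Suppose that $|\nabla\tilde w_i|\leq k\gamma_i$ on $T_i^{-1}(\sn\smallsetminus B_i)$. By \eqref{eq:bubble} and \eqref{eq:geometry}, the function $\mathsf r_i:=(T_i)_*\tilde w_i-b_iG_{x_i}$ satisfies
$$|\mathsf r_i|+r|\nabla\mathsf r_i|\lesssim(\gamma_i+k^{-2})(kr)^{-s-1}\qquad\text{for }r=|\zeta-x_i|\geq\rho/4 .$$
Lemma \ref{lem:system} gives $\gamma_i\lesssim k^{-2}$ for $|i|\geq2$, and $\gamma_{\pm1}\lesssim\theta^4$. In particular,
\begin{equation}\label{eq:near0}
|v^\iota-H_0|+k^{-1}|\nabla(v^\iota-H_0)|\lesssim\theta^4\qquad\text{in }B_0 .
\end{equation}

The points at distance $\asymp\eps$ from $\bar y_\iota$ correspond to $r=|\zeta-x_0|\approx\theta/k$. There, \eqref{eq:near0} and Taylor's formula give $|v^\iota|+r|\nabla v^\iota|\lesssim\fm+\theta^2$. In the original frame this becomes $|\nabla v^\iota|\lesssim\theta^s(\fm+\theta^2)/\eps$. Applying this to the other crowns, we get $\gamma_0\lesssim\fe$.

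Let $\tilde H_j$ be obtained from $H_j$ by replacing $\Phi$ with a local solution of $L\tilde\Phi=0$ that has the same $1$-jet at $x_j$ and is bounded in $C^2$. Since $\Phi$ is bounded in $C^{1,3/4}$, the function $\mathsf r:=v-b_jG_{x_j}-\tilde H_j$ satisfies
\begin{equation}\label{eq:expansion}
|\mathsf r|+k^{-1}|\nabla\mathsf r|\lesssim\fe_j,\qquad\text{while}\qquad|v|+k^{-1}|\nabla v|\lesssim1,\qquad\text{on }\partial B_j .
\end{equation}

\textbf{Step 2:} Reduction to a flux.

Put $|X|_j:=|X|+k|X(x_j)|$. Let $Y$ be the sum of the terms $Y_i$ of the bubbles that move, and $Y'$ the sum of the others. By \eqref{eq:projected}, \eqref{eq:variation} and conformal invariance,
$$\dot I=\int_{B_j}Y'\cD_Xv-\int_{\sn\smallsetminus B_j}Y\cD_Xv+\begin{cases}-\int_{B_j}(Lv-Qf(v))\cD_Xv&\text{if }j\neq0,\\[2pt] \int_{\sn\smallsetminus B_0}(Lv-Qf(v))\cD_Xv&\text{if }j=0.\end{cases}$$
In $B_j$ we have $|Y'|+k^{-1}|\nabla Y'|\lesssim1$. Outside $B_j$ we have $|Y|+r|\nabla Y|\lesssim(kr)^{-N-2}$, where $r=|\zeta-x_j|$. The function $v$ is bounded in $B_{\rm c}$, and $|v|$ has bounded mean on each $B_i$. After integration by parts, the first two integrals are therefore $\tilde O(k^{-N}|X|_j)$.

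By \eqref{eq:div}, the last term is minus the flux of $\cV_X(v)-QF(v)X$ through $\partial B_j$, plus an integral over a part of $\partial\cK\smallsetminus B_0$. By \eqref{eq:obstacle}, this integral occurs only if $|j|\leq C$. It is $\tilde O(k^{-s-1}|X|_j)$ by \eqref{eq:pressure}, because $|g_{\rm c}'|\approx1$ on that set. The flux of $QF(v)X$ is $\tilde O(k^{-N}|X|_j)$. By \eqref{eq:expansion} and Lemma \ref{lem:flux}, the flux of $\cV_X(v)$ is $b_j\cD_XH_j(x_j)+\tilde O(k^{-s}\fe_j|X|_j)$.
\end{proof}

\begin{lemma}\label{lem:hard}
For each crown and each $\dot h\in\cX$,
$$\partial_hI[\dot h]=a_*^2A_0\Big(\cH[h,\dot h]+o(\theta^{1/2})\|\dot h\|_*\Big).$$
\end{lemma}

\begin{proof}
The variation of $(\alpha_j,x_j)$ is produced by a dilation at $x_j$ and a rotation. For their sum $X$ we have $\cD_XH_j(x_j)=\dot\alpha_jH_j(x_j)+\dot x_j\cdot\nabla H_j(x_j)$. Since $\dot\xi_0=0$, we have $k|\dot x_j|\leq C|j|^{1/2}\|\dot h\|$. So the errors in Lemma \ref{lem:force} add up to $\tilde O(k^{-s}\theta\|\dot h\|)$, and
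$$\frac{\partial_hI[\dot h]}{a_*^2A_0}=E'(\beta,\xi)[\dot h]+\sum_je^{\beta_j}\big(\phi(x_j)\dot\alpha_j+\nabla\phi(x_j)\cdot\dot x_j\big)+\tilde O(\theta\|\dot h\|).$$
As $\|h\|^2+\|\beta-\alpha\|_{\ell^2}\lesssim\theta$, the first term is $\cH[h,\dot h]+\tilde O(\theta\|\dot h\|)$. In the sum we may drop the factors $e^{\beta_j}$, with an error of the same size.

Write $\phi_j:=\phi(x_j)$, and let $\psi_j$ be the derivative of $\phi(x_j)$ with respect to $t_j$, with $\phi$ held fixed. The $C^{1,3/4}$ bound gives
$$\tfrac{k_\iota}{2\pi}(\phi_{j+1}-\phi_j)=\psi_j+O\big(\|h\|\,|\nabla\phi(x_j)|+k^{-3/4}\big),$$
and the remainder is $\tilde O(\theta)$ in $\ell^2$. By Lemma \ref{lem:Phi} and Parseval's identity, $\sum(1+m^2)|\hat\phi_m|^2=o(\theta)$ and
$$\sum_j(\phi_j\dot\alpha_j+\psi_j\dot t_j)=\sum_m\hat\phi_m\,\overline{\big(\hat{\dot\alpha}_m-\ii m\hat{\dot t}_m\big)}+\tilde O(\theta\|\dot h\|).$$
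By Lemma \ref{lem:ring}, this is $o(\theta^{1/2})\|\dot h\|_*$. The terms with $\dot z_j$ are $o(\theta^{1/2})\|\dot z\|_{\ell^2}$, and the same lemma applies to them.
\end{proof}

\subsection{Moving the crowns and the obstacle}

We return to the original frame. Put
$$d_\iota:=d(y_\iota,Z),\qquad\Gamma_\iota:=\frac{2\lambda\eps}{\mathcal E}\int_{\partial\cK\cap B(\bar y_\iota,\eps\sqrt\theta)}F(v)\geq0 .$$
Then $\Gamma_\iota=0$ unless $\iota\leq n_0$ and $d_\iota=O(\sqrt\theta)$. If equality holds in \eqref{eq:wall} for $\iota$, then $\Gamma_\iota\approx\theta^{-2}\to\infty$, by \eqref{eq:pressure}.

\begin{lemma}\label{lem:soft}
Assume that $\fm\leq\theta^3$. For bounded variations of $(\omega,\lambda,Z)$, with all $h^\iota$ fixed,
$$\frac{\dot I}{\mathcal E}=\frac d{dt}\Big(-\lambda^{-\sigma}W(\omega)+\kappa\lambda^N|e^ZK|\Big)-\sum_{\iota\leq n_0}\Gamma_\iota\dot d_\iota+o\Big(1+\sum_\iota\Gamma_\iota\Big).$$
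\end{lemma}

\begin{proof}
\textbf{Step 1:} The far field of a crown.

Use normal coordinates $x$ at $x_0$, with first coordinate $x^1$ along the circle $\{z=0\}$. For $|x|\approx\theta/k$, Taylor's formula, \eqref{eq:near0} and $\fm\leq\theta^3$ give
$$v^\iota=\tfrac s2a_*\Big(\sum_{j\neq0}\ell_j^{-N}\Big)\big(N(x^1)^2-|x|^2+o(|x|^2)\big),$$
together with the corresponding expansion of the gradient. Indeed, the displayed factor times $|x|^2$ is $\approx\theta^2$, whereas the affine part and the error in \eqref{eq:near0} are $\tilde O(\theta^3)$.

At these points $U_0\sim a_*|x|^{-s}$, and $g_{\rm c}(x)$ lies at distance $\sim4\mu_0/|x|$ from $\bar y_\iota$. So, in normal coordinates $y$ at $\bar y_\iota$ and for $|y|\asymp\eps$,
$$\nabla v^\iota=\fq(k_\iota)\nabla\partial_{e_\iota}^2|y|^{-s}+o(1).$$
The main term is of order one, by \eqref{eq:eps}. Moreover, $\nabla w_{\rm o}\to0$, and $v=1+o(1)$ outside the balls $B(\bar y_\iota,\eps\sqrt\theta)$.

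\textbf{Step 2:} The motion of a crown.

The variation moves all bubbles of the crown $\iota$ by one rotation field $X_\iota$. It satisfies $|X_\iota|\leq C$ and $|X_\iota(\bar y_\iota)|\leq C\eps$. Let $B:=B(\bar y_\iota,c\eps)$, with $c$ small. We argue as in Step 2 of the proof of Lemma \ref{lem:force}, now with $\cD_{X_\iota}v=X_\iota\cdot\nabla(v-1)$.

The terms with $Y$ and $Y'$ are $o(\eps^N)$. This follows from integration by parts, because $|Y'|+\eps|\nabla Y'|\leq C$ in $B$, $\int_B|v-1|=o(\eps^N)$, and $|Y|+r|\nabla Y|\lesssim(kr)^{-N-2}$ at distance $r\geq c\eps$ from $\bar y_\iota$. Hence the contribution of this crown to $\dot I$ is
$$-\big(\text{flux of }\cV_{X_\iota}(v)\text{ through }\partial B\big)-2\int_{\partial\cK\cap B}\big(F(v)-F(1)\big)X_\iota\cdot\nn+o(\eps^N).$$

By Step 1, the flux agrees up to $o(\eps^N)$ with the corresponding Euclidean flux for the sum of the $n$ quadrupole fields. As in Lemma \ref{lem:flux}, only the mixed term survives. It equals $\fq(k_\iota)\partial_{e_\iota}^2(X_\iota\cdot\nabla\Psi)(\bar y_\iota)$, where $\Psi$ is the field of the other quadrupoles. By \eqref{eq:V} and \eqref{eq:eps}, these terms add up to $\mathcal E\big(\frac d{dt}(\lambda^{-\sigma}W)+o(1)\big)$.

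\textbf{Step 3:} The motion of the obstacle.

Let $X$ be the field that moves $\cK$. By \eqref{eq:variation}, its contribution is
$$2F(1)\tfrac d{dt}|\cK|+2\int_{\partial\cK}\big(F(v)-F(1)\big)X\cdot\nn.$$
By \eqref{eq:eps}, the first term gives the volume term of the statement. In the integrals of Steps 2 and 3, only $F(v)$ on the sets $\partial\cK\cap B(\bar y_\iota,\eps\sqrt\theta)$ contributes more than $o(\eps^N)$. On these sets, $(X_\iota-X)\cdot\nn=\eps(\lambda\dot d_\iota+o(1))$. This proves the lemma.
\end{proof}

\section{Infinitely many solutions}\label{sec:multiple}

We conclude with Wa\.zewski's retract argument; see \cite{co}. The \emph{exit faces} of $\cB$ are $|\omega_-|=\kappa^{2/3}$ and $\|h_-^\iota\|_*=\theta^{1/2}$. The other equalities in \eqref{eq:box} and \eqref{eq:wall} define the \emph{entrance faces}. By \eqref{eq:cage}, the equality $|Z|=\delta$ does not occur in $\cB$.

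\begin{lemma}\label{lem:faces}
Let $\kappa$ be small and then $k$ large. At each point of $\partial\cB$ there is a vector along which $\dot I<0$, which points strictly outward at every exit face through the point and strictly inward at every entrance face through it.
\end{lemma}

\begin{proof}
By \eqref{eq:cage}, the vector $\dot Z=-Z$ increases, at a rate of at least $c\eps$, each distance for which equality holds in \eqref{eq:wall}. By \eqref{eq:variation} and \eqref{eq:pressure}, it changes $I$ at the rate $\tilde O(\eps k^{-s})$.

\textbf{Case 1:} $\|h^\iota_\pm\|_*=\theta^{1/2}$ for some $\iota$ and some sign, or $\fm>\theta^3$.

In the first event, take $\dot h^\iota:=h^\iota_--h^\iota_+$ for all such $\iota$, and apply Lemma \ref{lem:hard}.

Otherwise, take a crown that realizes $\fm$, and apply Lemma \ref{lem:force} with $j=0$. Let $X$ be a dilation at $x_0$, or a rotation of size $1/k$ that moves $x_0$ along $\nabla H_0(x_0)$, chosen so that $\cD_XH_0(x_0)\geq c\fm$. Note that $\fe_0\lesssim\theta\fm$. The dilation is a variation of $\alpha_0$. The rotation is equivalent to moving all $x_j$, $j\neq0$, by $-X$. After adding to $X$ a rotation of size $O(1/k)$ that fixes $x_0$, this is a variation $\dot h\in\cX$ with $\|\dot h\|\leq C$.

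In both events we have $-\dot I\gtrsim k^{-s}\theta^3\|\dot h\|$. The points $g_{\rm c}(x_{\pm1})$ move with speed $\tilde O(k^{-1}\|\dot h\|)$. We add a multiple of $-Z$ of size $\tilde O(\theta\|\dot h\|)$, so that the vector points inward at the faces \eqref{eq:wall}. This changes $\dot I$ by $\tilde O(k^{-s-1}\|\dot h\|)$, which is negligible because $k^{-1}\leq\theta^4$. A further arbitrarily small perturbation takes care of the faces in $\omega$ and $\lambda$.

\textbf{Case 2:} The remaining points of $\partial\cB$.

Here Lemma \ref{lem:soft} applies. The constants $c$, $C$ and $C_1$ below do not depend on $\kappa$.

At a face in $\omega$, take $\dot\omega:=(-\omega_+,\omega_-)$ and $\dot Z:=-C_1\kappa^{2/3}Z$. By \eqref{eq:cage}, we can choose $C_1$ so that $\dot d_\iota\geq\kappa^{2/3}$ whenever $d_\iota\leq\delta/2$. Then \eqref{eq:morse} gives
$$\dot I/\mathcal E\leq-c\kappa^{4/3}+C\kappa^{5/3}+o(1).$$

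At a face in $\lambda$, take $\dot\lambda:=\pm1$, pointing inward, and $\dot Z:=-\kappa Z$. By \eqref{eq:morse},
$$\partial_\lambda\big(-\lambda^{-\sigma}W+\kappa\lambda^N|e^ZK|\big)=N\kappa\big(\lambda^{N-1}|e^ZK|-\lambda^{-\sigma-1}|K|\big)+O(\kappa^{4/3}).$$
The main term is negative at $\lambda=\frac12$ and positive at $\lambda=2$. So $\dot I/\mathcal E\leq-c\kappa+C\kappa^{4/3}+o(1)$.

At a face \eqref{eq:wall}, take $\dot Z:=-Z$. Then $\dot I/\mathcal E\leq C-\frac\delta8\sum\Gamma_\iota\to-\infty$.

Fix $\kappa$ so that the first two bounds are negative for large $k$. All three vectors point inward at the faces \eqref{eq:wall}. At a point that lies on several faces, we add the corresponding vectors.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}$(i)$]
Suppose that $I$ has no critical point in $\cB$. By Lemma \ref{lem:faces} and a partition of unity, there is a smooth vector field near the compact set $\cB$ along which $\dot I<0$, and which crosses each face in the prescribed direction. Every trajectory leaves $\cB$ through an exit face, at a time that depends continuously on its initial point. So the union of the exit faces is a deformation retract of $\cB$.

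By \eqref{eq:cage}, the scaling $Z\mapsto tZ$ deforms $\cB$, preserving the exit faces, onto its intersection with $\{Z=0\}$. This intersection is a product of closed balls. Thus $\cB$ is contractible, while the union of the exit faces has the homotopy type of a sphere. This is a contradiction.

So, for every large $k$, Lemma \ref{lem:reduction} gives a solution $v$ of \eqref{eq:sphere} with $\cK$ in place of $K$. As $\cK$ is a conformal image of $K$, it yields a solution of \eqref{eq:problem}.

The function $(g_j^{-1})_*v=w_j+o_j$ is bounded on $D_j$ and tends to $u_j$ in $L^1$, uniformly in $j$. Both signs occur among the $u_j$, so $v$ changes sign. Finally,
$$N J_\cK(v)=\sum_j\int_{D_j}Q_j|w_j+o_j|^{p+1}=\big(|\sn|+o(1)\big)\Big(1+\sum_\iota k_\iota\Big)\to\infty .$$
This completes the proof.
\end{proof}

\end{document}
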